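\documentclass[11pt]{article}
\usepackage{lmodern}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{algorithm,algorithmic}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newenvironment{ntheorem}[1]{\smallskip\noindent{\bf Theorem~#1.}\it}{\par\smallskip}

\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Step}{\mbox{\sc Step}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cost}{cost}

\title{Approximation Schemes for Weighted Matroid Parity and\\
Matroid Capacitated $b$--Matching Problems in Nonbipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

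\begin{document}
\maketitle

\begin{abstract}
We give a polynomial time approximation scheme for maximum weight matroid
parity in general matroids. This problem contains weighted non-bipartite
$b$--matching and weighted matroid intersection, and the best guarantee
previously known for it was the $1/2$ of the greedy algorithm. The scheme is
deterministic and finds a $(1-\delta)$ approximation on $m$ pairs in time
$m^{O(1/\delta)}$, which is optimal in the oracle model up to the constant in
the exponent. For $b$--matching with an arbitrary matroid at each vertex, it
runs in near linear time on graphs of bounded degree. The algorithm rests on a
bound on the edges of the parity polytope, and on a perturbation of the
objective under which only short edges of that polytope can ever become
improving. We also improve the approximation factor of weighted matroid
$k$--parity for every $k$. We obtain $k-1+\delta$, and by a second algorithm
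$k/2+O(\sqrt{k\ln k})$. The previous leading term, even for the intersection
of $k$ matroids, was about $0.72k$.
\end{abstract}

\section{Introduction}

Ahn and Guha \cite{AG} gave near linear time approximation schemes for weighted
$b$--matching in non-bipartite graphs, with and without edge capacities. In
those problems a vertex limits only the number of its chosen edges. Here we ask
whether approximation schemes survive when a vertex may impose any matroid.

\begin{definition}\label{def:matchoid}
In the {\bf matroid capacitated $\mathbf b$--matching} problem, also called the
matchoid problem, the input is a multigraph $G=(V,E)$ with $m$ edges (loops are
allowed), weights $w_e\ge 0$, and for each vertex $v$ a matroid $M_v$ on the
edge ends at $v$. A set of edges is feasible if its ends at $v$ are independent
in $M_v$ for every $v$. We seek a feasible set of maximum weight. We write
$\Delta\ge2$ for an upper bound on the number of ends at a vertex.
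\end{definition}

Capacitated $b$--matching is the case where $M_v$ is uniform of rank $b_v$ and
an edge of capacity $c$ has $c$ parallel copies. Passing to the direct sum of
the $M_v$ leads to the case $k=2$ of the next problem.

\begin{definition}\label{def:parity}
In the {\bf matroid $\mathbf k$--parity} problem, $k\ge2$, the input is a
matroid $M=(S,\I)$, a partition $E$ of $S$ into $m$ {\bf blocks} of size $k$,
and rational weights $w_e\ge0$ on the blocks. A set $A\subseteq E$ is
{\bf feasible} if the union $S(A)$ of its blocks lies in $\I$. We seek a
feasible set of maximum weight $\OPT$. We write $r$ for the largest size of a
feasible set. The case $k=2$ is called {\bf matroid parity}, and its blocks are
called pairs.
\end{definition}

Matroids are accessed through independence oracles. Matroid parity is
equivalent to matroid matching, and the intersection of $k$ matroids is a
special case of $k$--parity. An algorithm is an $f$ approximation, or has
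\emph{factor} $1/f$, if it always returns weight at least $f\cdot\OPT$.

For uniform matroids much is known. After \cite{AG} came the linear time
schemes of Huang and Pettie \cite{HP} and the regularization framework of Chen
\cite{Chen}, and a recent preprint \cite{OpenAI} reports an almost linear time
exact algorithm for the unweighted case. For linearly represented matroids,
parity can be solved exactly: without weights by Lov\'asz \cite{Lovasz}, and
with weights by Iwata and Kobayashi \cite{IK}.

For general matroids an exact solution takes exponentially many queries
\cite{Lovasz,JK}, so an approximation scheme is the most one can hope for. Lee,
Sviridenko and Vondr\'ak \cite{LSV} found one for the \emph{unweighted}
problem. The weighted problem was left open. Soto \cite{Soto} obtained a scheme
for strongly base orderable matroids, and \cite{LSV} obtained a $2/3$
approximation for matchoids. To our knowledge nothing better than the greedy
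$1/2$ was known for weighted matroid parity in general.

For larger $k$, the unweighted problem admits factor $k/2+\delta$ \cite{LSV}.
With weights, factor $k-1+\delta$ is known for the intersection of $k$ matroids
\cite{LSV2}. The best bound we know of for weighted $k$--parity is the factor
$(k+1)/(2\ln2)$ of Singer and Thiery \cite{ST}, which for large $k$ is also the
best for intersection.

\subsection{Existing Approaches and Challenges}

\paragraph{Linear Programming Formulations.}
The schemes in \cite{AG,Chen} rely on the odd set description of the matching
polytope, and on the fact that large odd sets can be neglected. No comparable
description is available for matroid parity. The natural relaxations have
linear integrality gap, and bringing it down to a constant takes a linear
number of Sherali--Adams rounds \cite{LSV}.

\paragraph{Local Search.}
Two matchings of a graph differ by alternating paths and cycles. These can be
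cut into short pieces, and each piece can be exchanged on its own. Hence a
matching that is far from optimal has a small improvement. Strong base
orderability is what allows the same argument in \cite{Soto}. In a general
matroid two exchanges may each be feasible while their union is not, so the
pieces cannot be assembled from single exchanges. The analysis in \cite{LSV}
repairs an exchange by attaching further exchanges to it. The attachments do
not hurt cardinality, but they may lose weight, and they make the neighborhood
size exponential in $1/\delta$.

\subsection{Contributions}

\paragraph{Main Results.}
Our first theorem gives the approximation scheme.

\begin{theorem}[{\sc Weighted Matroid Parity}]\label{thm:ptas}
For every fixed integer $q\ge1$, a deterministic polynomial time algorithm
finds a $q/(q+1)$ approximation to weighted matroid parity with $O(r^qm^q)$
independence queries. In particular a $(1-\delta)$ approximation can be found
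in time $m^{O(1/\delta)}$ times a polynomial in the input length.
\end{theorem}

Any guarantee better than $(q-1)/q$ needs $\Omega(m^q)$ queries, already when
$r\le q$ (Section~\ref{sec:lower}). So the exponent of $m$ is optimal for
bounded $r$, and a near linear time scheme for all matroids cannot exist. One
does exist when the degrees are bounded.

\begin{theorem}[{\sc Matroid Capacitated $b$--Matching}]\label{thm:linear}
Suppose the weights are integers in $[1,\poly m]$ and $0<\delta<1$. A
deterministic algorithm finds a $(1-\delta)$ approximation to matroid
capacitated $b$--matching with $\Delta^{O(1/\delta)}\,m\log m$ oracle calls and
operations on $O(\log(m/\delta))$-bit integers.
\end{theorem}

This is the matroid counterpart of the step from $2/3$ to $1-\delta$ taken in
\cite{AG}. It does not improve the running times known for uniform matroids.
For the next theorem put $\lambda(x)=\ln(1+x)/x$, a function that decreases
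from $1$ to $0$ on $(0,\infty)$.

\begin{theorem}[{\sc Weighted $k$--Parity}]\label{thm:k}
For every fixed $k\ge2$, weighted matroid $k$--parity has deterministic
polynomial time algorithms with the following factors:
\begin{enumerate}[(a)]
\item $k-1+1/q$, for any fixed integer $q\ge1$;
\item any fixed number larger than
$\displaystyle \rho(k,\gamma)=\frac{k}{(1+\lambda(\gamma))(1-\lambda(k\gamma))}$,
for any $\gamma>0$.
\end{enumerate}
A suitable $\gamma$ gives factor $k/2+O(\sqrt{k\ln k})$.
\end{theorem}

Thus the weighted problem has the leading term $k/2$ that was known for the
unweighted one. Theorem~\ref{thm:k} improves on the earlier factors for
$k$--parity for every $k\ge2$, and for the intersection of $k$ matroids for
every $k\ge6$. Some values for $k$--parity follow.

\begin{center}
\begin{tabular}{l|ccccccc}
$k$ & 2 & 3 & 4 & 5 & 6 & 10 & 100\\ \hline
greedy and \cite{ST} & 2 & 2.89 & 3.61 & 4.33 & 5.05 & 7.94 & 72.86\\
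Theorem~\ref{thm:k} & $1+\delta$ & $2+\delta$ & $3+\delta$ & $4+\delta$
 & 4.93 & 7.62 & 59.94
\end{tabular}
\end{center}

\paragraph{Technical Themes.}
{\em The Polytope.} Let $\P\subseteq\mathbb R^E$ be the convex hull of the
incidence vectors of the feasible sets. Two feasible sets are \emph{adjacent}
if their vectors span an edge of $\P$. The facets of $\P$ are out of reach, but
its edges obey a simple bound.

\begin{theorem}\label{thm:edge}
If $A$ and $B$ are adjacent feasible sets of a matroid $k$--parity instance,
then $|B\setminus A|\le(k-1)|A\setminus B|+1$. For $k=2$, adjacent sets differ
in size by at most one.
\end{theorem}

When $M$ is a partition matroid with unit capacities, this follows from
Chv\'atal's description of adjacency in stable set polytopes \cite{Chvatal}.
For $k=2$ it can also be derived from the closure of M-convex functions on jump
systems under aggregation, due to Kobayashi, Murota and Tanaka \cite{KMT}. We
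give a short direct proof for all $k$.

\smallskip
{\em Perturbation.} Ahn and Guha perturb the constraints so that few of them
matter. We perturb the objective so that few edges of $\P$ matter. As in the
Hungarian method, every chosen block is charged a price $t$, which falls to
zero. While it falls, each block of the current solution earns a bonus at a
small rate. For $k=2$, a fall in the price helps a move along an edge of $\P$
by at most one unit of rate, whereas the bonus hurts it in proportion to the
number of blocks it removes. So long moves never become profitable, and the
short ones can be enumerated. The solution therefore stays \emph{exactly}
optimal for the perturbed weights, and we never have to cut a long improvement
into pieces. Favoring the current solution by a small amount is familiar from
the scaling algorithms for graphs \cite{GT,DP}. Those algorithms certify
optimality with blossom duals; here Theorem~\ref{thm:edge} takes their place.

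\smallskip
{\em Many Prices.} Theorem~\ref{thm:k}(b) also lowers a price, and exchanges
one block for several. Exchanges of this kind are standard for set packing
\cite{CH,Berman}, and a decreasing weight threshold appears in \cite{ST}. Our
analysis applies an unweighted counting argument in the style of \cite{LSV} at
every price and integrates the result.

\paragraph{Roadmap.}
Section~\ref{sec:warmup} treats the unweighted problem as a warmup.
Section~\ref{sec:frame} develops the perturbation framework and proves
Theorems~\ref{thm:ptas} and~\ref{thm:k}(a). Both sections assume
Theorem~\ref{thm:edge}, which is proved in Section~\ref{sec:edge}.
Sections~\ref{sec:linear} and~\ref{sec:large} prove Theorems~\ref{thm:linear}
and~\ref{thm:k}(b). Section~\ref{sec:lower} recalls the lower bound.

\section{Short Swaps and the Unweighted Problem}\label{sec:warmup}

Fix an integer $q\ge1$ and put
\[ \eta=k-2+1/q. \]
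For a vector $c\in\mathbb R^E$ we write $c(A)=\sum_{e\in A}c_e$.

\begin{definition}
A {\bf swap} at a feasible set $A$ is a pair $(R,C)$ with $R\subseteq A$ and
$C\subseteq E\setminus A$ such that $(A\setminus R)\cup C$ is feasible. Its
{\bf gain} under $c$ is $c(C)-c(R)$. It is an {\bf edge swap} if
$(A\setminus R)\cup C$ is adjacent to $A$. It is {\bf short} if $|R|\le q-1$
and $|C|=(k-1)|R|+1$.
\end{definition}

A vertex of a polytope maximizes a linear function if and only if no adjacent
vertex is better. So $A$ maximizes $c$ over the feasible sets if and only if
every edge swap at $A$ has gain at most zero. Our algorithms never test
adjacency.

\begin{lemma}\label{lem:rate}
A short swap has $|C|-(1+\eta)|R|=1-|R|/q>0$. An edge swap that is not short
has $|C|-(1+\eta)|R|\le0$.
\end{lemma}

\begin{proof}
We have $|C|-(1+\eta)|R|=|C|-(k-1)|R|-|R|/q$, which gives the first claim. By
Theorem~\ref{thm:edge}, an edge swap that is not short has either
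$|C|\le(k-1)|R|$, or $|C|=(k-1)|R|+1$ and $|R|\ge q$. This gives the second.
\end{proof}

\begin{corollary}\label{cor:unweighted}
If there is no short swap at $A$, then $|B|\le(1+\eta)|A|$ for every feasible
$B$.
\end{corollary}

\begin{proof}
Let $c_e=1+\eta$ on $A$ and $c_e=1$ elsewhere. By Lemma~\ref{lem:rate} no edge
swap has positive gain. Hence $|B|\le c(B)\le c(A)=(1+\eta)|A|$.
\end{proof}

For $k=2$ this shows that swaps of size $O(1/\delta)$ suffice for the
unweighted scheme of \cite{LSV}. The proof does not carry over to an arbitrary
weighted local optimum, since a long edge swap with $|C|=|R|$ may have large
gain. The next section keeps such swaps from arising.

\section{Prices, Bonuses, and Weighted Matroid Parity}\label{sec:frame}

\subsection{A Perturbation Framework}

In this subsection the weights may have either sign. A \emph{state} consists of
a feasible set $A$, a price $t\in\mathbb R$, and bonuses
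$u\in\mathbb R^E_{\ge0}$. Gains are always taken under the \emph{reduced
weights}
\[ c_e=w_e+u_e-t. \]
The initial state has $A=\emptyset$, $u=0$ and $t\ge\max_ew_e$. There are two
operations.

\begin{itemize}
\item $\Step(\tau,\mu)$ lowers $t$ by $\tau$ and raises $u_e$ by $\mu$ for each
$e\in A$. It is \emph{legal} if $\tau\ge0$, $\mu\ge\eta\tau$, and afterwards
every short edge swap at $A$ has gain at most zero.
\item Applying a swap $(R,C)$ replaces $A$ by $(A\setminus R)\cup C$ and leaves
$t$ and $u$ unchanged. It is \emph{legal} if the gain is exactly zero.
\end{itemize}

A block keeps its bonus when it leaves $A$. Observe that $\Step(\tau,\mu)$
changes the gain of a swap $(R,C)$ at $A$ by
\begin{equation}\label{eq:change}
\tau(|C|-|R|)-\mu|R|.
\end{equation}

\begin{theorem}\label{thm:frame}
Consider any sequence of legal operations from the initial state. Let
$I=\sum\tau|A|$ and $J=\sum\mu|A|$, where the sums range over the steps and $A$
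is the set held during the step. In the resulting state $A$ maximizes $c$ over
the feasible sets, and every feasible $B$ satisfies
\[ w(B)-t|B|\le I+J, \qquad\qquad w(A)-t|A|\ge I. \]
\end{theorem}

\begin{proof}
We prove optimality by induction. Initially $c\le0$, so $\emptyset$ is optimal.
A legal swap changes neither $c$ nor the value $c(A)$. Consider a legal step.
Before it, every edge swap has gain at most zero. Since $\mu\ge\eta\tau$, the
change \eqref{eq:change} is at most $\tau(|C|-(1+\eta)|R|)$. By
Lemma~\ref{lem:rate} this is at most zero for an edge swap that is not short.
The short edge swaps are covered by legality. So after the step no edge swap
has positive gain, and $A$ is still optimal.

A step raises $c(A)$ by $(\tau+\mu)|A|$ and raises $u(E)$ by $\mu|A|$. A legal
swap changes neither quantity. Hence $c(A)=I+J$ and $u(E)=J$. As $u\ge0$,
\[ w(B)-t|B|\le c(B)\le c(A)=I+J
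\quad\mbox{and}\quad
w(A)-t|A|=c(A)-u(A)\ge I. \qedhere \]
\end{proof}

\subsection{Applying the Framework to Weighted Parity}

Algorithm~\ref{alg:main} takes $\mu=\eta\tau$ and lowers the price until the
gain of some short swap reaches zero.

\begin{algorithm}[ht]
\caption{Weighted matroid $k$--parity with parameter $q$}\label{alg:main}
\begin{algorithmic}[1]
\STATE $A\leftarrow\emptyset$, $u\leftarrow0$, $t\leftarrow\max_ew_e$.
\LOOP
\STATE Let $\tau$ be the minimum of $\dfrac{c(R)-c(C)}{1-|R|/q}$ over all short
swaps $(R,C)$ at $A$ ($\infty$ if there is none).
\STATE If $\tau\ge t$, perform $\Step(t,\eta t)$ and {\bf return} $A$.
\label{line:stop}
\STATE Perform $\Step(\tau,\eta\tau)$ and apply a swap that attains the minimum.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorems~\ref{thm:ptas} and~\ref{thm:k}(a)]
Suppose all operations so far were legal. By Theorem~\ref{thm:frame} every swap
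has gain at most zero, so $\tau\ge0$. By \eqref{eq:change} and
Lemma~\ref{lem:rate}, $\Step(\tau',\eta\tau')$ raises the gain of a short swap
by $\tau'(1-|R|/q)$. Hence this step is legal for every $0\le\tau'\le\tau$, and
for $\tau'=\tau$ the chosen swap has gain exactly zero. So all operations are
legal.

At the end $t=0$ and $J=\eta I$. Theorem~\ref{thm:frame} gives
\[ \OPT\le(1+\eta)I\le(1+\eta)w(A)=(k-1+1/q)\,w(A). \]
For $k=2$ this is $w(A)\ge\frac q{q+1}\OPT$.

A short swap increases $|A|$, so there are at most $r+1$ iterations. Each tests
at most $\sum_{j<q}\binom rj\binom m{(k-1)j+1}$ sets for feasibility. For $k=2$
and $r\ge1$ the total is $O(r^qm^q)$. The numbers $t$ and $u_e$ lie in
$[0,k\max_ew_e]$, and an iteration multiplies their common denominator with the
weights by at most $q^2$. So all numbers have polynomial length. Taking
$q=\lceil1/\delta\rceil$ gives the last claim of Theorem~\ref{thm:ptas}.
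\end{proof}

Theorem~\ref{thm:frame} holds at every price, so it also applies to
minimization. Deciding whether there is a feasible set of a prescribed size is
intractable, but a small loss in size suffices to beat the optimal cost.

\begin{corollary}
Let $k=2$ and let the pairs have costs $\cost(e)\ge0$. With $O(r^qm^q)$ queries
we can find feasible sets $A_0,A_1,\ldots$ with $|A_j|=j$ such that for every
feasible $B$ and every integer $0\le j\le\frac q{q+1}|B|$, the set $A_j$ is
defined and $\cost(A_j)\le\frac q{q+1}\cost(B)$.
\end{corollary}

\begin{proof}
Run Algorithm~\ref{alg:main} with $w=-\cost$, starting from $t=0$. Replace
line~\ref{line:stop} by a test that stops when there is no short swap. Each swap
increases $|A|$ by one, so by Corollary~\ref{cor:unweighted} the run passes
through a set $A_j$ of each required size. At that moment $t\le0$, and
Theorem~\ref{thm:frame} gives
$|t||B|-\cost(B)\le(1+\eta)(|t|j-\cost(A_j))$. Now use $(1+\eta)j\le|B|$.
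\end{proof}

\section{Proof of Theorem~\ref{thm:edge}}\label{sec:edge}

\paragraph{An Overview.}
We start from the polytope of the matroid and build the blocks by merging two
classes of elements at a time. An edge created by a merge turns out to be the
sum of two edges that existed before it. We track a quantity that is at most
$2$ on every edge, is subadditive on such sums, and drops by $2$ in the merge.

\smallskip
For a partition $\Pi$ of $S$, let $\I_\Pi$ be the family of independent sets
that are unions of classes of $\Pi$. Let $\P_\Pi\subseteq\mathbb R^S$ be the
convex hull of their incidence vectors. For $X,Y\in\I_\Pi$ define
\[ \psi_\Pi(X,Y)=\bigl||X|-|Y|\bigr|+
\sum_{U\in\Pi:\ U\subseteq X\sd Y}(2-|U|). \]
We use three elementary facts about a polytope with $0/1$ vertices.
\begin{enumerate}[($\mathcal F$1)]
\item Fixing some coordinates to $0$ or $1$ defines a face. Two vertices of a
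face are adjacent in the face if and only if they are adjacent in the polytope.
\item Two vertices are adjacent if and only if they are the only vertices that
maximize some linear function.
\item If two adjacent vertices have the same sum as another pair of vertices,
then the two pairs coincide.
\end{enumerate}

\begin{lemma}\label{lem:psi}
For every partition $\Pi$ of $S$, if $X$ and $Y$ are adjacent in $\P_\Pi$ then
$\psi_\Pi(X,Y)\le2$.
\end{lemma}

\begin{proof}
We use induction on the number of merges needed to obtain the partition from
singletons.

Suppose first that all classes are singletons, and assume $|X|\le|Y|$. If
$|X|<|Y|$, there is $y\in Y\setminus X$ with $X+y$ independent. The set $Y-y$
is independent too, so $Y=X+y$ by ($\mathcal F$3). If $|X|=|Y|$, apply
symmetric basis exchange \cite{Brualdi} to the truncation of $M$ to rank $|X|$.
It gives $x\in X\setminus Y$ and $y\in Y\setminus X$ with $X-x+y$ and $Y-y+x$
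independent, so $Y=X-x+y$ by ($\mathcal F$3). In both cases $\psi_\Pi(X,Y)=2$.

Now suppose the lemma holds for $\Pi$. Let $\Pi'$ be obtained by merging two
classes $U$ and $W$, and let $X,Y$ be adjacent in $\P_{\Pi'}$. Put
\[ \G=\{Z\in\I_\Pi\mid X\cap Y\subseteq Z\subseteq X\cup Y\}. \]
By ($\mathcal F$1), $\G$ is the vertex set of a face of $\P_\Pi$. Since $X$ and
$Y$ are unions of classes of $\Pi'$, there are two cases.

\medskip\noindent{\bf Case I: $U\cup W$ is disjoint from $X\sd Y$.}
Every member of $\G$ agrees with $X$ on $U\cup W$, so $\G\subseteq\I_{\Pi'}$.
Thus $\G$ is also the vertex set of the face of $\P_{\Pi'}$ obtained by fixing
the same coordinates. By ($\mathcal F$1), $X$ and $Y$ are adjacent in $\P_\Pi$.
Hence $\psi_{\Pi'}(X,Y)=\psi_\Pi(X,Y)\le2$.

\medskip\noindent{\bf Case II: $U\cup W\subseteq X\sd Y$.}
By symmetry assume $U\cup W\subseteq Y\setminus X$. Let $\G_{00}$ consist of
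the members of $\G$ that contain neither $U$ nor $W$. Let $\G_{10}$ consist of
those that contain $U$ but not $W$, and $\G_{11}$ of those that contain both.
Then $X\in\G_{00}$, $Y\in\G_{11}$ and $Y\setminus W\in\G_{10}$.

By ($\mathcal F$2), choose $z\in\mathbb R^S$ whose only maximizers over
$\I_{\Pi'}$ are $X$ and $Y$. As $\G_{00}$ and $\G_{11}$ are contained in
$\I_{\Pi'}$, the set $X$ is the unique maximizer of $z$ over $\G_{00}$, and $Y$
is the unique maximizer over $\G_{11}$. These two properties survive a small
perturbation of $z$, and they are all that we need from $z$. So we may assume
that $z$ also has a unique maximizer $Z$ over $\G_{10}$.

Add $z(X)-z(Z)$ to one coordinate of $z$ in $U$. This shifts the values on
$\G_{10}$ equally and leaves those on $\G_{00}$ unchanged. The new vector has
exactly the maximizers $X$ and $Z$ over $\G_{00}\cup\G_{10}$. That family is
the vertex set of the face of $\P_\Pi$ obtained from $\G$ by fixing $W$ to $0$.
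So $X$ and $Z$ are adjacent in $\P_\Pi$. Similarly, add $z(Z)-z(Y)$ to one
coordinate of the original $z$ in $W$. The maximizers over
$\G_{10}\cup\G_{11}$ are then exactly $Z$ and $Y$. This family is the vertex
set of the face obtained from $\G$ by fixing $U$ to $1$, so $Z$ and $Y$ are
adjacent in $\P_\Pi$.

Since $Z\in\G$, the set $X\sd Y$ is the disjoint union of $X\sd Z$ and
$Z\sd Y$, and both are unions of classes of $\Pi$. So the sum in $\psi_\Pi$ is
additive, while its first term obeys the triangle inequality. By induction,
\[ \psi_\Pi(X,Y)\le\psi_\Pi(X,Z)+\psi_\Pi(Z,Y)\le4. \]
Passing to $\Pi'$ replaces $(2-|U|)+(2-|W|)$ by $2-|U|-|W|$. Therefore
$\psi_{\Pi'}(X,Y)=\psi_\Pi(X,Y)-2\le2$.
\end{proof}

\begin{ntheorem}{\ref{thm:edge}}
If $A$ and $B$ are adjacent feasible sets of a matroid $k$--parity instance,
then $|B\setminus A|\le(k-1)|A\setminus B|+1$. For $k=2$, adjacent sets differ
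in size by at most one.
\end{ntheorem}

\begin{proof}
Take $\Pi=E$. Repeating each coordinate $k$ times is an affine isomorphism from
$\P$ to $\P_\Pi$, so $S(A)$ and $S(B)$ are adjacent in $\P_\Pi$. With
$R=A\setminus B$ and $C=B\setminus A$, Lemma~\ref{lem:psi} gives
\[ k(|C|-|R|)+(2-k)(|C|+|R|)\le2. \]
The left side equals $2|C|-2(k-1)|R|$. For the last claim, apply the bound in
both directions.
\end{proof}

\section{Matroid Capacitated $b$--Matching in Near Linear Time}
\label{sec:linear}

Here $k=2$, $\eta=1/q$, and the blocks are the edges of $G$. We make two
changes to Algorithm~\ref{alg:main}. We examine only connected swaps, which can
be maintained locally. We also round the bonuses up, so that all numbers stay
small integers.

\begin{lemma}\label{lem:connected}
If $(R,C)$ is an edge swap at $A$, then the edges of $R\cup C$ form a connected
subgraph of $G$.
\end{lemma}

\begin{proof}
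Otherwise $R\cup C$ splits into nonempty sets $D_1,D_2$ with no common vertex.
Let $B=A\sd(R\cup C)$. At each vertex, $A\sd D_i$ agrees with $A$ or with $B$,
so it is feasible. The incidence vectors of $A\sd D_1$ and $A\sd D_2$ have the
same sum as those of $A$ and $B$. This contradicts ($\mathcal F$3).
\end{proof}

\begin{lemma}\label{lem:round}
Let $0\le j<q$ and $g\ge0$ be integers, and let
$\tau^*=g+j\lceil g/(q-j)\rceil$. Every integer $\tau\in[0,\tau^*]$ satisfies
$\tau-j\lceil\tau/q\rceil\le g$, with equality at $\tau=\tau^*$.
\end{lemma}

\begin{proof}
Let $\nu=\lceil g/(q-j)\rceil$, so that $(q-j)(\nu-1)<g\le(q-j)\nu$. Then
$q(\nu-1)<\tau^*\le q\nu$. Hence $\lceil\tau^*/q\rceil=\nu$, which gives the
equality. Let $\tau\le\tau^*$ and $\nu'=\lceil\tau/q\rceil\le\nu$. If
$\nu'=\nu$ then $\tau-j\nu'\le\tau^*-j\nu=g$. If $\nu'<\nu$ then
$\tau-j\nu'\le(q-j)\nu'<g$.
\end{proof}

Call a connected set $D$ of at most $2q-1$ edges a \emph{candidate}. It is
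\emph{active} if $(D\cap A,D\setminus A)$ is a short swap at $A$, and then its
\emph{class} is $j=|D\cap A|$. By Lemma~\ref{lem:connected}, every short edge
swap comes from an active candidate.

\begin{algorithm}[ht]
\caption{Matroid capacitated $b$--matching}\label{alg:linear}
\begin{algorithmic}[1]
\STATE Let $q=\lceil2/\delta\rceil$ and multiply all weights by $qm(m+1)$.
\STATE $A\leftarrow\emptyset$, $u\leftarrow0$, $t\leftarrow\max_ew_e$.
\LOOP
\STATE For each nonempty class $j$, let $-g_j$ be the largest gain in the
class, and let $\tau_j=g_j+j\lceil g_j/(q-j)\rceil$.
\STATE Let $\tau$ be the minimum of $t$ and the $\tau_j$. Perform
$\Step(\tau,\lceil\tau/q\rceil)$.
\STATE If $t=0$ {\bf return} $A$. Otherwise apply a swap of largest gain from a
class $j$ with $\tau_j=\tau$.
\ENDLOOP
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
All numbers in Algorithm~\ref{alg:linear} are integers. If the operations so
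far were legal, then $g_j\ge0$ by Theorem~\ref{thm:frame}. By
\eqref{eq:change}, the step raises each gain in class $j$ by
$\tau-j\lceil\tau/q\rceil$. Lemma~\ref{lem:round} shows that the step is legal
and that the applied swap has gain zero.

There are at most $m+1$ steps, and each has $\mu\le\tau/q+1$. Hence
$J\le I/q+m(m+1)$. We may assume $\OPT>0$, so after scaling
$m(m+1)\le\OPT/q$. Theorem~\ref{thm:frame} at $t=0$ gives
$\OPT\le(1+1/q)w(A)+\OPT/q$. Therefore
\[ w(A)\ge\frac{q-1}{q+1}\,\OPT\ge(1-\delta)\OPT. \]

It remains to bound the running time. An edge shares a vertex with at most
$2\Delta$ edges, counting itself. A candidate containing an edge $e$ can be
traversed from $e$ in $4q-4$ moves between such edges. So at most
$(2\Delta)^{4q-4}=\Delta^{O(q)}$ candidates contain $e$, and they can be listed
in $\Delta^{O(q)}$ time. Whether a candidate is active depends only on the
edges of $A$ at its vertices, and takes $O(q)$ oracle calls to decide.

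Let $\bar\mu$ be the sum of the values $\mu$ over all steps so far. Store
$w'_e=w_e+u_e-\bar\mu$ for $e\in A$, and $w'_e=w_e+u_e$ for $e\notin A$. The
number $w'_e$ changes only when $e$ enters or leaves $A$. An active candidate
$D$ of class $j$ has gain
\[ w'(D\setminus A)-w'(D\cap A)-t-j\bar\mu. \]
Keep one heap per class, with key $w'(D\setminus A)-w'(D\cap A)$. A step
changes no key and no status. A swap affects only the $\Delta^{O(q)}$
candidates that share a vertex with it, and we recompute those. There are at
most $m$ swaps, so the total work is $\Delta^{O(q)}m\log m$. Finally $t$,
$\bar\mu$ and the keys are bounded in absolute value by $\poly(m,q)$.
\end{proof}

\section{The Weighted $k$--Parity Problem for Large $k$}\label{sec:large}

This section proves Theorem~\ref{thm:k}(b), and does not use
Theorem~\ref{thm:edge}.

\subsection{An Exchange Lemma}

The next lemma combines the multiple exchange property of Greene and Magnanti
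\cite{GM} with a count of the kind used in \cite{LSV}. We derive it from the
matroid partition theorem of Edmonds \cite{Edmonds}: given matroids $N_a$ on a
common ground set $Y$, the set $Y$ can be partitioned into sets $Y_a$
independent in $N_a$ if and only if $\sum_a\rk_{N_a}(Z)\ge|Z|$ for all
$Z\subseteq Y$.

\begin{lemma}\label{lem:exchange}
Let $A$ and $B$ be feasible, and suppose $A+b$ is infeasible for every
$b\in B\setminus A$. There are pairwise disjoint sets
$L_a\subseteq B\setminus A$, for $a\in A$, such that $|L_a|\le k$, each
$(A-a)\cup L_a$ is feasible, and
\[ 2|B|\le k|A|+\sum_{a\in A}|L_a|. \]
\end{lemma}

\begin{proof}
Contract $S(A\cap B)$ and put $L_a=\emptyset$ for $a\in A\cap B$. Since
$2|A\cap B|\le k|A\cap B|$, it suffices to treat disjoint $A$ and $B$.

Let $X=S(A)$. Choose $Y_0\subseteq S(B)$ so that $X\cup Y_0$ is a basis of
$X\cup S(B)$, and let $Y=S(B)\setminus Y_0$. Let $\rk$ be the rank function of
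$M/Y_0$. In this matroid $X$ and $Y$ are independent and $X$ spans $Y$. In
particular $|Y|\le|X|=k|A|$.

For $a\in A$, let $N_a$ be the restriction to $Y$ of the matroid
$M/(Y_0\cup(X\setminus a))$. For $Z\subseteq Y$ we have $\rk(Z\cup X)=|X|$, so
\[ k-\rk_{N_a}(Z)=\rk(Z\cup X)-\rk(Z\cup(X\setminus a)). \]
By submodularity, the sum of the right side over $a\in A$ is at most
$\rk(Z\cup X)-\rk(Z)=k|A|-|Z|$. Hence $\sum_a\rk_{N_a}(Z)\ge|Z|$, and $Y$ has a
partition into sets $Y_a$ independent in $N_a$. The displayed identity also
shows $|Y_a|\le k$.

Every block of $B$ meets $Y$, because a block inside $Y_0$ could be added to
$A$. Let $L_a$ consist of the blocks of $B$ that have exactly one element in
$Y$, this element being in $Y_a$. Then $|L_a|\le k$, and the elements of
$(A-a)\cup L_a$ lie in the independent set $Y_0\cup(X\setminus a)\cup Y_a$. All
other blocks of $B$ have at least two elements in $Y$. Therefore
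$2|B|-\sum_a|L_a|\le|Y|\le k|A|$.
\end{proof}

\subsection{The Algorithm and its Analysis}

Fix $\gamma>0$ and a rational $\beta\ge1/(1-\lambda(k\gamma))$. Thus $\beta>1$
and
\begin{equation}\label{eq:beta}
\beta\lambda(k\gamma)\le\beta-1.
\end{equation}
Discard blocks of weight zero. We use two kinds of \emph{moves} at a feasible
set $A$, both required to give a feasible set.
\begin{itemize}
\item An \emph{addition} inserts one block $b\notin A$. It is \emph{enabled} at
price $t$ if $w_b\ge t$.
\item A \emph{replacement} removes one block $a\in A$ and inserts a set
$C\subseteq E\setminus A$ with $1\le|C|\le k$. It is \emph{enabled} at price
$t$ if $w_b\ge t$ for all $b\in C$ and
\begin{equation}\label{eq:enabled}
\sum_{b\in C}(w_b-t)\ge\beta w_a-t.
\end{equation}
\end{itemize}
Each move is enabled exactly when $t\le\theta$, for a threshold
$\theta\in\mathbb R\cup\{-\infty\}$ that can be read off from these conditions.

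\begin{algorithm}[ht]
\caption{Weighted matroid $k$--parity for large $k$}\label{alg:large}
\begin{algorithmic}[1]
\STATE $A\leftarrow\emptyset$, $t\leftarrow\max_ew_e$.
\WHILE{some move at $A$ has a positive threshold}
\STATE Choose a move with the largest threshold $\theta$. Set
$t\leftarrow\min\{t,\theta\}$ and apply the move.
\ENDWHILE
\STATE $t\leftarrow0$. {\bf return} $A$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:time}
Algorithm~\ref{alg:large} applies $O(m^2)$ moves and makes $m^{O(k)}$ queries.
\end{lemma}

\begin{proof}
No move decreases $|A|$, and at most $m$ moves increase it. Number the blocks
$1,\ldots,m$ by nondecreasing weight. The sum of the numbers in $A$ lies in
$[0,m^2]$, and a move that increases $|A|$ lowers it by at most $m$. Any other
move replaces a block by a strictly heavier one and raises the sum. The moves
at $A$ can be listed with $m^{O(k)}$ queries.
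\end{proof}

Think of the price as falling continuously. For a price $t>0$ at which no move
is applied, let $A_t$ be the set held at that price, with $A_t=\emptyset$ above
the initial price. No move at $A_t$ is enabled at $t$, and every $a\in A_t$ has
$w_a\ge t$. From now on $A$ denotes the output. Let $W$ be the total weight
removed by replacements, counted with multiplicity.

\begin{lemma}\label{lem:value}
$\displaystyle\int_0^\infty|A_t|\,dt\le w(A)-(\beta-1)W$.
\end{lemma}

\begin{proof}
Follow the sum of $w_a-t$ over the current set. It starts at $0$ and ends at
$w(A)$. As the price falls it grows at rate $|A_t|$. An addition does not
decrease it. By \eqref{eq:enabled}, a replacement that removes $a$ increases it
by at least $(\beta-1)w_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:k}(b)]
Let $B$ be an optimal solution and $B_t=\{b\in B\mid w_b>t\}$. Define
\[ \varphi_b(t)=\max\Bigl\{0,\,1-\frac{w_b-t}{\gamma t}\Bigr\}\quad(0<t<w_b),
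\qquad
h_a(t)=\min\Bigl\{k,\,\frac{\beta w_a-t}{\gamma t}\Bigr\}\quad(0<t\le\beta w_a). \]
Both functions are nonnegative on their domains.

Fix a price $t>0$ at which no move is applied. No addition is enabled, so
Lemma~\ref{lem:exchange} applies to $A_t$ and $B_t$. No replacement is enabled
either, so $\sum_{b\in L_a}(w_b-t)\le\beta w_a-t$ for every $a\in A_t$. (This
also holds when $L_a=\emptyset$.) Since
$1-\varphi_b(t)=\min\{1,(w_b-t)/(\gamma t)\}$ and $|L_a|\le k$, we get
$\sum_{b\in L_a}(1-\varphi_b(t))\le h_a(t)$. The sets $L_a$ are disjoint, and so
\begin{equation}\label{eq:price}
2|B_t|\le k|A_t|+\sum_{b\in B_t}\varphi_b(t)+\sum_{a\in A_t}h_a(t).
\end{equation}

We integrate \eqref{eq:price} over $t>0$. The left side gives $2w(B)$. The
function $\varphi_b$ vanishes below $w_b/(1+\gamma)$, and
\[ \int_0^{w_b}\varphi_b(t)\,dt
=\int_{w_b/(1+\gamma)}^{w_b}\Bigl(1+\frac1\gamma-\frac{w_b}{\gamma t}\Bigr)dt
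=(1-\lambda(\gamma))\,w_b. \]
The function $h_a$ equals $k$ below $t_a=\beta w_a/(1+k\gamma)$. Using
\eqref{eq:beta},
\[ \int_0^{\beta w_a}h_a(t)\,dt
=kt_a+\frac{\beta w_a}{\gamma}\ln(1+k\gamma)-\frac{\beta w_a-t_a}{\gamma}
=k\beta\lambda(k\gamma)\,w_a\le k(\beta-1)w_a. \]
Every block that ever enters the solution is either in $A$ or removed at some
point. So the last sum in \eqref{eq:price} integrates to at most
$k(\beta-1)(w(A)+W)$. Together with Lemma~\ref{lem:value} this gives
\[ (1+\lambda(\gamma))\,w(B)
\le k\bigl(w(A)-(\beta-1)W\bigr)+k(\beta-1)\bigl(w(A)+W\bigr)
=k\beta\,w(A). \]
The factor is therefore $k\beta/(1+\lambda(\gamma))$, which tends to
$\rho(k,\gamma)$ as $\beta$ decreases to $1/(1-\lambda(k\gamma))$. The running
time is polynomial by Lemma~\ref{lem:time}.

For $\gamma=\sqrt{(\ln k)/k}$ we have $\lambda(\gamma)\ge1-\gamma/2$ and
$\lambda(k\gamma)=O(\gamma)$. Hence
$\rho(k,\gamma)=\frac k2(1+O(\gamma))=k/2+O(\sqrt{k\ln k})$.
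\end{proof}

We now verify the comparison made in the introduction. For $k\le5$, part (a)
with large $q$ beats both $k$ and $(k+1)/(2\ln2)$. For $k\ge6$ take $\gamma=2$.
Then $\rho(k,2)<(k+1)/(2\ln2)$ is equivalent to
\[ (1-\lambda(2k))(1+1/k)>\frac{2\ln2}{1+\lambda(2)}=0.8947\ldots \]
For $k\ge17$ this holds because $1-\lambda(34)>0.895$. For $6\le k\le16$ direct
evaluation shows that the left side exceeds $0.91$. Also $\rho(6,2)<5$, and
$(k+1)/(2\ln2)<k-1$ for $k\ge7$, so the bound of \cite{LSV2} is improved for
all $k\ge6$. The last column of the table uses $\gamma=1/2$.

\section{The Dependence on $\delta$}\label{sec:lower}

The construction below is due to Lov\'asz \cite{Lovasz} and to Jensen and Korte
\cite{JK}. We include it to show that Theorems~\ref{thm:ptas}
and~\ref{thm:linear} have the right form.

\begin{lemma}
Let $m>q\ge2$. An algorithm for unweighted matroid parity that, with
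probability at least $2/3$, returns a set of size more than
$\frac{q-1}q\OPT$ must make at least $\frac23\binom mq-1$ queries in the worst
case, even on instances with $r\le q$.
\end{lemma}

\begin{proof}
Let $M_0$ have as independent sets all sets of at most $2q$ elements, except
the unions of $q$ pairs. For a set $H$ of $q$ pairs, let $M_H$ be the same
except that $S(H)$ is independent. These are paving matroids, since two
excluded sets share at most $2q-2$ elements. On $M_H$ the only acceptable
answer is $H$. The runs on $M_H$ and on $M_0$ agree until $S(H)$ is queried.
So for each $H$, the run on $M_0$ queries $S(H)$ or returns $H$ with
probability at least $2/3$. Summing over $H$ gives the bound.
\end{proof}

Taking $q=\lceil1/\delta\rceil-1$ shows that, for fixed small $\delta$, a
$(1-\delta)$ approximation needs $m^{\Omega(1/\delta)}$ queries. The same
instance is a matroid capacitated $b$--matching instance with one vertex, $m$
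loops and $\Delta=2m$. Hence the factor $\Delta^{O(1/\delta)}$ in
Theorem~\ref{thm:linear} cannot be replaced by $\Delta^{o(1/\delta)}$. We do
not know whether the lower order term in Theorem~\ref{thm:k}(b) can be removed.

\end{document}
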